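\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The polynomial Bogolyubov problem for groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

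\begin{abstract}
Let $G$ be a finite simple group of Lie type and $A$ a subset of density $\alpha$. Then $AA^{-1}AA^{-1}$ contains a subgroup of index at most $\alpha^{-C}$, where $C$ is an absolute constant. More precisely, any product of three non-empty subsets contains a coset of a subgroup whose index is polynomially bounded in terms of their densities. In unbounded rank, the first statement was known for special linear groups. The proof rests on an analogue of exponential character bounds for sets which are not invariant under conjugation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $A$ a non-empty subset, of density $\alpha=|A|/|G|$. When $G=\F_2^n$, Bogolyubov's lemma says that $A+A+A+A$ contains a subgroup whose index is bounded in terms of $\alpha$ alone. Sanders \cite{Sa} made the bound quasi-polynomial, and the polynomial Bogolyubov conjecture asks for $\alpha^{-C}$. This paper settles the corresponding question for groups of Lie type.

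\begin{problem}\label{PB}
Is there an absolute constant $C$ such that, for every finite simple group $G$ of Lie type and every subset $A$ of density $\alpha>0$, the set $AA^{-1}AA^{-1}$ contains a subgroup of index at most $\alpha^{-C}$?
\end{problem}

The natural approach is to count factorizations. Write $\E$ for a uniform average. If $f\colon G\to\CC$ and $\rho$ is a unitary representation, put $\rho(f):=\E_g f(g)\rho(g)$. If $\rho$ affords $\chi\in\Irr(G)$, put
$$w_\chi(f):=\chi(1)\,\|\rho(f)\|_{\HS}^2,$$
so that $\sum_\chi w_\chi(f)=\E|f|^2$. Let $f_i:=(|G|/|A_i|)1_{A_i}$ be the normalized indicator functions of three sets $A_1,A_2,A_3$. With convolution defined by averaging, Parseval's identity and Fourier inversion give
\begin{equation}\label{Fourier}
\begin{split}
\|f_1*f_2-1\|_2^2&\le\sum_{\chi\ne1}\frac{w_\chi(f_1)w_\chi(f_2)}{\chi(1)},\\
\|f_1*f_2*f_3-1\|_\infty&\le\sum_{\chi\ne1}\Bigl(\frac{w_\chi(f_1)w_\chi(f_2)w_\chi(f_3)}{\chi(1)}\Bigr)^{1/2}.
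\end{split}
\end{equation}
The first sum bounds the proportion of $G$ lying outside $A_1A_2$. If the second is less than $1$, then $A_1A_2A_3=G$.

Gowers \cite{Go} and Nikolov and Pyber \cite{NP} showed that $A_1A_2A_3=G$ once the product of the three densities exceeds $1/D$, where $D$ is the least degree of a non-trivial irreducible character. This answers Problem~\ref{PB} in bounded rank, where $D$ exceeds a fixed power of $|G|$. For a classical group of dimension $n$ over $\F_q$, however, $D$ is at most about $q^n$, while the problem concerns densities as small as $q^{-cn^2}$.

Evra, Kindler, and Lifshitz \cite{EKL} solved the problem for $\SL_n(q)$. They use the tensor rank of Gurevich and Howe \cite{GH}, together with a hypercontractive inequality for ``global'' functions, in the spirit of \cite{KLLM}, on the additive group of $n\times n$ matrices. Inside that group $\SL_n(q)$ has density about $1/q$, whereas the unitary, symplectic, and orthogonal groups are very sparse. As far as we know, the problem has remained open for those groups. For alternating groups, which we do not treat, Keevash and Lifshitz \cite{KL} have results in a restricted range of densities.

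\begin{theorema}\label{Main}
Problem~\ref{PB} has an affirmative answer.
\end{theorema}

This is a consequence of a statement about three unrelated sets, which extends the Gowers--Nikolov--Pyber criterion to all densities.

\begin{theorema}\label{Three}
There is an absolute constant $C$ with the following property. Let $G$ be a finite simple group of Lie type, and let $A_1,A_2,A_3$ be subsets whose densities have product $\alpha>0$. Then there are a subgroup $H$ with $[G:H]\le\alpha^{-C}$ and elements $x,y,z\in G$ such that
\begin{equation}\label{goal}
|A_1A_2\cap xHy|\ge 0.99\,|H|\qquad\text{and}\qquad A_1A_2A_3\supseteq xHz.
\end{equation}
\end{theorema}

Taking the $A_i$ equal to a subgroup shows that a polynomial bound is the best one can hope for. Two factors do not suffice to cover a whole coset. Indeed, if $A_1$ has density $1/2$ and $A_2=(G\smallsetminus A_1)^{-1}$, then $1\notin A_1A_2$, and a large simple group has no proper subgroup of bounded index.

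The proof shares its use of character levels and of a zeta function with the work of Larsen, Taylor, and Tiep \cite{LTT} on Fuchsian groups. They sort the characters of $\GL_n(q)$ by the level $j$ of \cite{GLT}, and they move the estimation of a character value to a subgroup, at a cost such as $n^j(j!)^2q^{4j^2}$ or $n^{3j}$ which comes from counting orbits and constituents. When $j/n$ is small, this cost is a small power of $\chi(1)$, which is roughly $q^{nj}$. The resulting exponential bound \cite[Theorem~2.9]{LTT} is then summed over the characters by means of the zeta function of \cite{LiSh}.

If $f$ is the normalized indicator function of the class of $g$, then $w_\chi(f)=|\chi(g)|^2$. We prove an analogous bound for $w_\chi(f)$ when $f$ is not a class function.

By a \emph{classical group of dimension $n$} we mean one of the groups $G=\SL(V)$, $\SU(V)$, $\Sp(V)$ with $q$ odd, or $\Omega(V)$, where $V=\F_q^n$ and the associated bilinear or Hermitian form $(\cdot,\cdot)$ is non-degenerate. Symplectic groups in characteristic $2$ will be reduced to their orthogonal subgroups. Given a decomposition $V=V_0\oplus V_1$, required to be orthogonal if there is a form, we call
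$$K=\{g\in G\mid g|_{V_0}=1,\ gV_1=V_1\}$$
a \emph{standard subgroup of corank $\dim V_0$}. In particular, $G$ and $1$ are standard. A function $f\colon G\to\CC$ is \emph{$\delta$-global} if
$$\E_{h\in K}|f(gh)|\le[G:K]^{\delta}$$
for all $g\in G$ and all standard $K$.

\begin{theorema}\label{Bound}
For every $\epsilon>0$ there exist $\delta>0$ and $n_0$ such that, if $G$ is a classical group of dimension $n\ge n_0$ over any finite field and $f$ is $\delta$-global, then
$$w_\chi(f)\le\chi(1)^\epsilon\qquad\text{for all }\chi\in\Irr(G).$$
\end{theorema}

This should be compared with the bound $|\chi(g)|\le\chi(1)^\epsilon$ for elements with small centralizer \cite[Theorem~1.3]{GLT2}. The passage from a moment inequality to a Fourier bound for global functions, and from there to product sets by a density increment, follows \cite{KL,EKL}. The main new ingredient is the moment inequality itself, Theorem~\ref{moment}. It is proved directly on the Weil representations, for all types at once.

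Throughout, $q$ is the order of the field over which $V$ is a vector space, so it is a square in the unitary case. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\HS}$ is the unnormalized Hilbert--Schmidt norm. Norms of functions are taken with respect to the uniform probability measure.

\section{A moment bound for Weil representations}

Here we bound high moments of matrix coefficients of representations of small level. Until the end of \S4, $G$ is a classical group in characteristic $p$ whose dimension $n$ exceeds a suitable absolute constant. In particular $G$ is perfect, and $q^{n^2/3}\le|G|\le q^{n^2}$.

A standard subgroup $K$ of corank $j\le n/2$ is a classical group on $V_1$, and its standard subgroups are standard in $G$. The coset $gK$ is determined by $g|_{V_0}$ and $gV_1$, so
\begin{equation}\label{index}
[G:K]\le q^{2nj}.
\end{equation}

As an $\F_pG$-module, $V$ is simple with endomorphism ring $\F_q$. Its character group $\hat V$ is isomorphic to $V$, except when $G=\SL(V)$, in which case $\hat V\cong V^*\not\cong V$. An $\F_pG$-module is \emph{admissible of length $m$} if it is a direct sum of $m$ modules, each isomorphic to $V$ or $\hat V$. Submodules, quotients, and character groups of admissible modules are admissible.

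The submodule lattice of such a module is the product of the subspace lattices of $\F_q^a$ and $\F_q^b$, for some $a+b=m$. There are therefore at most $q^{mj}$ submodules of length $j$, at most $q^{mj}$ of colength $j$, and at most $q^{m^2}$ in all. The M\"obius function $\mu$ of the lattice is at most $q^{m^2}$ in absolute value.

Every element of an admissible module of length $j$ is fixed by a standard subgroup of corank at most $2j$. If there is a form, this is because $j$ vectors lie in a non-degenerate subspace of dimension at most $2j$. For $\SL(V)$, take $V_1$ inside the kernels of the given covectors and meeting the span of the given vectors trivially, and take $V_0$ containing that span.

\subsection{Heisenberg modules}
A \emph{Heisenberg module of length $m$} is a unitary representation $\omega$ of $G$ on a space $\cH$, together with unitary operators $W_x$ on $\cH$ indexed by an admissible module $P$ of length $m$, such that:
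\begin{enumerate}[\rm(a)]
\item $W_xW_y=\beta(x,y)W_{x+y}$ for a bicharacter $\beta$ of $P$;
\item $\omega(g)W_x\omega(g)^{-1}=W_{gx}$;
\item the pairing $[x,y]:=\beta(x,y)/\beta(y,x)$ is non-degenerate, and $N:=\dim\cH=|P|^{1/2}=q^{nm/2}$.
\end{enumerate}
Then $\beta$ is $G$-invariant, $\tr W_x=0$ for $x\ne0$, and the $W_x$ form an orthogonal basis of $\End(\cH)$. The complex conjugate of a Heisenberg module is one, and so is a tensor product, with the lengths adding. For $\chi\in\Irr(G)$, let $m(\chi)$ be the least length of a Heisenberg module in which $\chi$ occurs.

\begin{lem}\label{level}
For every $\chi\in\Irr(G)$, the number $m(\chi)$ is finite, and $\chi(1)\ge q^{m(\chi)n/12}$.
\end{lem}

\begin{proof}
The permutation module $\CC[V]$ is a Heisenberg module of length $2$, with $P=V\oplus\hat V$ and $(W_{(u,\xi)}\phi)(v)=\xi(v)\phi(v+u)$. The reducible Weil representations of $\Sp(V)$ and $\SU(V)$ are Heisenberg modules of length $1$, by their construction \cite{Ge}. The level $j$ of $\chi$ is the least number of factors in a tensor product containing $\chi$, the factors being $\CC[V]$ for $\SL$ and $\Omega$, and Weil representations for $\Sp$ and $\SU$; see \cite[\S1]{GLT} and \cite[Definition~3.2, Lemma~3.3]{GLT2}. Thus $m(\chi)\le2j$ in the first two cases and $m(\chi)\le j$ in the other two.

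For $\SL$ and $\SU$, put $q_0=q$ and $q_0=\sqrt q$ respectively. By \cite[Lemma~2.2, Theorem~1.3]{GLT}, we have $j\le n$ and $\chi(1)\ge q_0^{j(n-j)}/(2q_0+2)$, and also $\chi(1)\ge q_0^{n^2/4-4}$ if $j\ge n/2$. For large $n$ this gives $\chi(1)\ge q_0^{jn/5}$.

In the remaining cases put $k=\lfloor(j+2)/3\rfloor$ and apply \cite[Lemma~3.4, Theorem~1.5]{GLT2}. For $\Sp$ we get $j\le n+1$ and $\chi(1)\ge q^{k(n-k-1)/2}\ge q^{jn/12}$. For $\Omega$ we get $j\le n/2$ and $\chi(1)\ge q^{k(n-2k-2)}\ge q^{jn/6}$.
\end{proof}

Orthogonal complements in $P$ are taken with respect to $[\cdot,\cdot]$. Let $I$ be an \emph{isotropic} submodule, meaning that $I\subseteq I^\perp$. The $W_x$ with $x\in I$ commute, and we call the projections onto their joint eigenspaces the \emph{$I$-blocks}. These are the operators
\begin{equation}\label{block}
\E_{x\in I}\,\overline{\lambda(x)}\,W_x,\qquad\text{where }\lambda\colon I\to\CC^\times,\quad \lambda(x)\lambda(y)=\beta(x,y)\lambda(x+y).
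\end{equation}
The functions $\lambda$ have absolute value $1$ and form a torsor under $\hat I$. Each block has rank $N/|I|$. Conjugation by $\omega(g)$ or by $W_y$ permutes the blocks, and $W_y$ moves every block if $y\notin I^\perp$.

\begin{lem}\label{blocks}
Let $I$ and $J$ be isotropic submodules of $P$.
\begin{enumerate}[\rm(i)]
\item There is a unique $G$-invariant $I$-block $\Pi_I$. The stabilizer of any $I$-block contains a standard subgroup of corank at most $m$.
\item If $I\ne0$, the range of $\Pi_I$ is a Heisenberg module of length less than $m$.
\item If $J\subseteq I$, then $\Pi_I\le\Pi_J$. If $J\subseteq I^\perp$, then $\Pi_I\Pi_J=\Pi_{I+J}$.
\item $\|\Pi_I\Pi_J\|^2\le|J\cap I^\perp|/|J|$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The restriction of $\beta$ to $I$ is symmetric, and we need an invariant $\lambda$ in \eqref{block}. Suppose first that $I$ is simple. For $\SL(V)$ the restriction is trivial, since $V\not\cong\hat V$, and we take $\lambda=1$. Otherwise $I\cong V$ and $\beta(x,y)=\psi(c\,(x,y))$ with $c\in\F_q$, where $\psi$ is the canonical additive character of $\F_q$. For $\Sp(V)$, symmetry forces $c=0$. For $\Omega(V)$, take $\lambda(x)=\psi(-cQ(x))$, where $Q$ is the quadratic form with polarization $(\cdot,\cdot)$. For $\SU(V)$, symmetry forces $c=\bar c$; write $c=b+\bar b$ and take $\lambda(x)=\psi(-b\,(x,x))$.

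In general, write $I=\bigoplus I_a$ with $I_a$ simple, and take
$$\lambda\Bigl(\sum x_a\Bigr)=\prod_a\lambda_a(x_a)\prod_{a<b}\beta(x_a,x_b)^{-1}.$$
The set of $I$-blocks is therefore isomorphic to $\hat I$ as a $G$-set. Both assertions follow, since $\hat I$ is admissible of length at most $m/2$.

(ii) Choose a submodule $P'$ with $I^\perp=I\oplus P'$, and restrict the operators $W_x$, $x\in P'$, to the range of $\Pi_I$. The pairing is non-degenerate on $P'$, and $|P'|=(N/|I|)^2$.

(iii) The first assertion follows from uniqueness in (i). For the second, $\Pi_I\Pi_J$ is a projection onto a joint eigenspace for $I+J$, and it dominates $\Pi_{I+J}$.

(iv) Expand $\Pi_J$ by \eqref{block} in the product $\Pi_I\Pi_J\Pi_I$, and note that $\Pi_IW_y\Pi_I=0$ for $y\notin I^\perp$.
\end{proof}

\subsection{A norm compatible with tensor products}
For $T\in\End(\cH)$, define
$$\|T\|_*:=\max\ (|I|/N)^{1/2}\,\|\Pi T\Pi'\|_{\HS},$$
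where $I$ runs over the isotropic submodules of $P$, including $0$, and $\Pi,\Pi'$ run over the $I$-blocks. This norm is unchanged by taking adjoints or complex conjugates. The proof of the next result is modeled on the normal form for tripartite stabilizer states in \cite{BFG}.

\begin{prop}\label{tensor}
If $T_1,T_2$ are operators on Heisenberg modules $\cH_1,\cH_2$, then
$$\|T_1\otimes T_2\|_*\le\|T_1\|_*\|T_2\|_*.$$
\end{prop}

\begin{proof}
Let $J\subseteq P_1\oplus P_2$ be an isotropic submodule, and let $\Pi,\Pi'$ be $J$-blocks. Let $U_i$ be the projection of $J$ to $P_i$, and put $I_i=U_i\cap U_i^\perp$ and $J_1=J\cap P_1$. For $x,y\in J$ we have $[x_1,y_1][x_2,y_2]=1$. Hence $J_1\subseteq I_1$, and $x_1\in I_1$ if and only if $x_2\in I_2$. So $J_0:=J\cap(I_1\oplus I_2)$ projects onto both $I_i$, and $J/J_0\cong U_i/I_i$. Writing $r=|J/J_0|$, we obtain
\begin{equation}\label{orderJ}
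|J|=|J_1|\,|U_2|=r\,|J_1|\,|I_2|.
\end{equation}

We claim that for all $X_i\in\End(\cH_i)$,
\begin{equation}\label{entangled}
\|\Pi(X_1\otimes X_2)\Pi'\|_{\HS}^2\le r^{-1}\|X_1\|_{\HS}^2\|X_2\|_{\HS}^2.
\end{equation}
The left side is $\langle\Pi(X_1\otimes X_2)\Pi',X_1\otimes X_2\rangle$. By \eqref{block} it is at most
$$\E_{x,y\in J}\,|\langle W_{x_1}X_1W_{y_1},X_1\rangle|\,|\langle W_{x_2}X_2W_{y_2},X_2\rangle|.$$
The maps $X\mapsto W_uXW_v$ form a projective unitary representation of $U_i\times U_i$. Its commutator pairing has radical $I_i\times I_i$, so all its irreducible constituents have dimension $r$. Average the rank one operator $\langle\cdot,X_i\rangle X_i$ under conjugation by this representation. The result is positive, has trace $\|X_i\|_{\HS}^2$, and has eigenvalues of multiplicity at least $r$. Its norm is thus at most $\|X_i\|_{\HS}^2/r$, which gives
$$\E_{u,v\in U_i}|\langle W_uX_iW_v,X_i\rangle|^2\le\|X_i\|_{\HS}^4/r.$$
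Now \eqref{entangled} follows from the Cauchy--Schwarz inequality.

If $A$ is an $I_1$-block and $B$ is an $I_2$-block, then $A\otimes B$ commutes with $\Pi$ and $\Pi'$. Suppose $\Pi(A\otimes B)\ne0$. Then $B$ is determined by $A$, because $J_0$ projects onto $I_2$. Moreover $A\le\Pi_1$, where $\Pi_1$ is the $J_1$-block with $\Pi\le\Pi_1\otimes1$. The same holds for $\Pi'$, with $A',B',\Pi_1'$ in place of $A,B,\Pi_1$. Summing over these pairs and applying \eqref{entangled}, we get
\begin{align*}
\|\Pi(T_1\otimes T_2)\Pi'\|_{\HS}^2&=\sum_{A,A'}\|\Pi(AT_1A'\otimes BT_2B')\Pi'\|_{\HS}^2\\
&\le\frac1r\,\|\Pi_1T_1\Pi_1'\|_{\HS}^2\,\max_{B,B'}\|BT_2B'\|_{\HS}^2
\le\frac{N_1N_2}{r|J_1||I_2|}\,\|T_1\|_*^2\|T_2\|_*^2.
\end{align*}
By \eqref{orderJ}, this is the required bound.
\end{proof}

\subsection{Invariants and moments}
Let $\cH$ have length $m$. Then $\cK:=\cH\otimes\overline{\cH}=\End(\cH)$ is a Heisenberg module of length $2m$, on which $(x,y)\in P\oplus P$ acts by $X\mapsto W_xXW_y^*$. A submodule $L\subseteq P\oplus P$ is \emph{Lagrangian} if $L=L^\perp$. In that case $\Pi_L$ has rank one, and we choose a unit vector $\Phi_L$ in its range. Since $G$ is perfect, $\Phi_L$ is $G$-invariant. The length $d(L,L')$ of $L/(L\cap L')$ is a metric on the set of Lagrangian submodules.

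Bases of invariants of this kind are known for Clifford groups \cite{GNW}. Inverting their Gram matrix is the method of the Weingarten calculus \cite{CS}.

\begin{lem}\label{invariants}
If $1\le m\le n/10$, the orthogonal projection of $\cK$ onto $\cK^G$ has the form
$$X\mapsto\sum_{L,L'}c_{LL'}\langle X,\Phi_{L'}\rangle\Phi_L,\qquad\text{with}\qquad\sum_{L,L'}|c_{LL'}|\,q^{n\,d(L,L')/2}\le q^{8m^2}.$$
\end{lem}

\begin{proof}
We first show that the $\Phi_L$ span $\cK^G$. The basis $(W_z)$ identifies $\cK$ with the permutation module $\CC[P]$. Up to a scalar, $(x,y)$ acts as translation by $x-y$ composed with multiplication by the character $\beta(x,\cdot)/\beta(\cdot,y)$. By non-degeneracy, each pair consisting of a translation and a character of $P$ arises exactly once.

View an element of $P$ as an $m$-tuple of vectors, or of vectors and covectors. Its \emph{Gram data} are the values of the forms, or of the natural pairing, on its entries. By Witt's lemma, two tuples lie in the same $G$-orbit if and only if they satisfy the same linear relations and have the same Gram data. Here the determinant, spinor norm, or Dickson invariant can be corrected on a complement $V_1$ of dimension at least $n-2m$.

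Satisfying the same relations means generating the same submodule. By M\"obius inversion in the submodule, and Fourier inversion in the Gram data, $\cK^G$ is spanned by functions $\gamma1_R$. Here $R$ is a submodule, and $\gamma$ is an invariant function of absolute value $1$ for which $\gamma(z+z')/(\gamma(z)\gamma(z'))$ is a bicharacter.

Translation by an element of $R$ multiplies $\gamma1_R$ by a constant times a character of $R$, and that character has $[P:R]$ extensions to $P$. So the set $L$ of elements of $P\oplus P$ having $\gamma1_R$ as an eigenvector has order at least $|P|$. It is an isotropic submodule, hence Lagrangian, and $\gamma1_R$ is a multiple of $\Phi_L$.

Let $\Gamma$ be the Gram matrix of the $\Phi_L$. Lemma~\ref{blocks}(iv) gives $|\Gamma_{LL'}|\le q^{-n\,d(L,L')/2}$. For fixed $L$, there are at most $q^{mj}q^{2mj}$ Lagrangians $L'$ at distance $j$, as one sees by choosing $L\cap L'$ and then $L'/(L\cap L')$. Put $t=q^{n/2-3m-2}\ge1$. The matrix norm
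$$\|M\|_t:=\max_L\sum_{L'}|M_{LL'}|\,t^{d(L,L')}$$
is submultiplicative, and $\|\Gamma-1\|_t\le\sum_{j\ge1}q^{-2j}\le1/3$. Therefore $\Gamma$ is invertible and $\|\Gamma^{-1}\|_t\le3/2$. The $c_{LL'}$ are the entries of $\Gamma^{-1}$. There are at most $q^{2m^2}$ Lagrangians, and $q^{nd/2}\le q^{5m^2}t^d$ for $d\le m$. The sum in the statement is thus at most $\frac32q^{7m^2}$.
\end{proof}

Combining the last two results gives the moment inequality.

\begin{thm}\label{moment}
Let $(\omega,\cH)$ be a Heisenberg module of length $m\ge1$, let $T\in\End(\cH)$, and put $F(g)=\tr(T\omega(g))$. For every positive integer $k$ with $km\le n/10$,
$$\|F\|_{2k}\le q^{4km^2}\|T\|_*.$$
\end{thm}

\begin{proof}
Apply Lemma~\ref{invariants} to $\cH^{\otimes k}$, and let $\mathbf T=T^{\otimes k}\otimes\overline T^{\otimes k}$ act on the corresponding space $\cK$. Averaging over $G$ is the projection onto $\cK^G$, so
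$$\E|F|^{2k}=\sum_{L,L'}c_{LL'}\langle\mathbf T\Phi_L,\Phi_{L'}\rangle.$$
Put $J=L\cap L'$. Both $\Phi_L$ and $\Phi_{L'}$ lie in the range of $\Pi_J$, which has dimension $|L|/|J|=q^{n\,d(L,L')}$. By Proposition~\ref{tensor},
$$|\langle\mathbf T\Phi_L,\Phi_{L'}\rangle|\le\|\Pi_J\mathbf T\Pi_J\|_{\HS}\le q^{n\,d(L,L')/2}\,\|T\|_*^{2k}.$$
Hence $\E|F|^{2k}\le q^{8k^2m^2}\|T\|_*^{2k}$.
\end{proof}

\section{Some operator estimates}

Before applying Theorem~\ref{moment} to $\omega(f)$, we must suppress the constituents of small degree. Fix a Heisenberg module $\cH$ of length $m$, where $1\le m\le n/10$, and put
$$\Theta:=\sum_I\mu(0,I)\,\Pi_I,$$
the sum being over the isotropic submodules of $P$. The definition is suggested by \cite{MG}, where the constituents of deficient rank in tensor powers of symplectic Weil representations are located in such eigenspaces. The operator $\Theta$ is self-adjoint and commutes with $G$. Since $\sum_I|\mu(0,I)|\le q^{2m^2}$, we see from \eqref{block} that
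\begin{equation}\label{ell1}
\Theta=\sum_xa_xW_x\qquad\text{with}\qquad\sum_x|a_x|\le q^{2m^2}.
\end{equation}

\begin{lem}\label{Theta}
If $e$ is the orthogonal projection onto a $G$-submodule of $\cH$ of dimension $d$, then
$$\|\Theta e\|\le q^{10m^2}(d/N)^{1/2}.$$
\end{lem}

\begin{proof}
We begin by showing that for every isotropic submodule $J$,
\begin{equation}\label{cancel}
\|\Theta\Pi_J\|\le q^{2m^2}|J|^{-1/2}.
\end{equation}
For isotropic $I$, put $J_I=J\cap I^\perp$ and $\bar I=I+J_I$. Then $\bar I$ is isotropic, and Lemma~\ref{blocks}(iii) gives
$$\Pi_I\Pi_J=\Pi_I\Pi_{J_I}\Pi_J=\Pi_{\bar I}\Pi_J.$$
Adding a submodule of $J$ to $I$ does not change $J\cap I^\perp$. So if $M$ is in the image of the map $I\mapsto\bar I$, its fiber is $\{I\subseteq M\mid I+J_M=M\}$, and $J_I=J_M$ throughout this fiber. When $J_M\ne0$, the sum of $\mu(0,I)$ over the fiber vanishes by Weisner's theorem \cite[Corollary~3.9.3, dual form]{St}. Thus only the terms with $J_I=0$ survive in $\Theta\Pi_J$, and \eqref{cancel} follows from Lemma~\ref{blocks}(iv).

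Next let $L\subseteq P\oplus P$ be Lagrangian, regard $\Phi_L$ as an operator on $\cH$, and put $J=\{x\mid(x,0)\in L\}$. Then $\tr(W_x\Phi_L\Phi_L^*)=\langle W_x\Phi_L,\Phi_L\rangle$ vanishes for $x\notin J$, so $\Phi_L\Phi_L^*$ is a linear combination of $J$-blocks. It has trace $1$, and $\Pi_J\Phi_L=\Phi_L$. Therefore $\Phi_L\Phi_L^*=(|J|/N)\Pi_J$, and \eqref{cancel} yields
$$\|\Theta\Phi_L\|=(|J|/N)^{1/2}\|\Theta\Pi_J\|\le q^{2m^2}N^{-1/2}.$$
Finally, $e\in\cK^G$ and $\|e\|_{\HS}=d^{1/2}$. By Lemma~\ref{invariants}, $e$ is a linear combination of the $\Phi_L$ whose coefficients have absolute values summing to at most $q^{8m^2}d^{1/2}$.
\end{proof}

For a function $\phi$ on any finite group, let
$$\cE_N(\phi):=\sum_{\chi(1)\le N}w_\chi(\phi).$$
This is the squared norm of the projection of $\phi$ onto the span of the matrix coefficients of irreducible representations of degree at most $N$. For $f\colon G\to\CC$ and $K\le G$, let $f_{g,K}$ be the function $h\mapsto f(gh)$ on $K$. The restriction of such a matrix coefficient to a coset of a subgroup lies in the corresponding span for the subgroup. Hence, for $K\le S\le G$,
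\begin{equation}\label{restrict}
\cE_N(f_{g,S})\le\E_{h\in S}\,\cE_N(f_{gh,K}).
\end{equation}

Given $0<\eta<1$, fix an even integer $s\ge8/\eta$ and put $c=c(\eta):=\eta/(100s)$. If $1\le m\le cn$, then $q^{m^2}\le N^{2c}$, and so
\begin{equation}\label{absorb}
q^{10m^2}\le N^{\eta/4},\qquad 2q^{2sm^2}\le N^\eta.
\end{equation}

\begin{prop}\label{starbound}
Suppose $1\le m\le cn$. Let $f\colon G\to\CC$, and let $Y$ be the maximum of $\cE_N(f_{g,K})$ over all $g\in G$ and all standard subgroups $K$ of corank at most $m$. Then
$$\|\Theta^s\omega(f)\|_*\le N^{2\eta-1}\,Y^{1/2}.$$
\end{prop}

\begin{proof}
Put $T=\Theta^s\omega(f)=\omega(f)\Theta^s$, and let $\Pi,\Pi'$ be $I$-blocks. Let $S$ be the stabilizer of $\Pi'$ in $G$, and let $i=[G:S]$. By Lemma~\ref{blocks}(i) and \eqref{restrict}, we have $\cE_N(f_{g,S})\le Y$ for all $g$. Write $\Pi'=\Pi_-+\Pi_+$, where $\Pi_-$ projects onto the $S$-constituents of the range of $\Pi'$ which have degree less than $\Delta:=N^{1-\eta}/i$.

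An $S$-submodule of dimension less than $\Delta$ generates a $G$-submodule of dimension less than $N^{1-\eta}$. So the range of $\Pi_-$ lies in the sum $\cH_-$ of the $G$-constituents of degree less than $N^{1-\eta}$. Each eigenspace of $\Theta$ on $\cH_-$ contains an irreducible $G$-submodule. By Lemma~\ref{Theta} and \eqref{absorb}, the norm of $\Theta$ on $\cH_-$ is therefore at most $N^{-\eta/4}$, whence $\|\Theta^s\Pi_-\|\le N^{-2}$. Also $\|\omega(f)\|_{\HS}^2\le N\cE_N(f)\le NY$. Thus
\begin{equation}\label{small}
\|\Pi T\Pi_-\|_{\HS}\le N^{-3/2}Y^{1/2}.
\end{equation}

For the other part, let $g$ run over representatives of $G/S$ and put $\Pi'_g=\omega(g)\Pi'\omega(g)^{-1}$. Then
$$\Pi T\Pi_+=\frac1i\sum_g(\Pi\Theta^s\Pi'_g)\,\omega(g)\,\omega|_S(f_{g,S})\,\Pi_+.$$
A character $\sigma\in\Irr(S)$ occurring in the range of $\Pi_+$ has degree between $\Delta$ and $N$, and multiplicity at most $N/(|I|\sigma(1))$. Consequently
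$$\|\omega|_S(f_{g,S})\,\Pi_+\|_{\HS}^2\le\frac N{|I|}\sum_\sigma\frac{w_\sigma(f_{g,S})}{\sigma(1)^2}\le\frac{NY}{|I|\Delta^2}.$$
The $\Pi'_g$ are distinct $I$-blocks, and for each $x$ there is just one $I$-block $\Pi''$ with $\Pi W_x\Pi''\ne0$. So \eqref{ell1} gives $\sum_g\|\Pi\Theta^s\Pi'_g\|\le q^{2sm^2}$, and
$$(|I|/N)^{1/2}\,\|\Pi T\Pi_+\|_{\HS}\le\frac{q^{2sm^2}Y^{1/2}}{i\Delta}=q^{2sm^2}N^{\eta-1}Y^{1/2}.$$
Adding \eqref{small}, and using $|I|\le N$ and \eqref{absorb}, completes the proof.
\end{proof}

\section{Asymptotics of $w_\chi(f)$}

We now bound $w_\chi(f)$ by roughly the square root of the corresponding quantity for a standard subgroup. Theorem~\ref{Bound} follows on repeating this step a bounded number of times.\begin{prop}\label{step}
Let $0<\eta<1$, and let $\chi\in\Irr(G)$ satisfy $1\le m:=m(\chi)\le c(\eta)n$. Put $N=q^{nm/2}$. Suppose that $\|f\|_1\le1$ and $\|f\|_\infty\le q^{\delta n^2}$, where $\delta\le\eta^2/20$. Then, with $Y$ as in Proposition~\ref{starbound},
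$$N\le\chi(1)^{1+\eta}\qquad\text{and}\qquad w_\chi(f)\le N^{4\eta}\,Y^{1/2}.$$
\end{prop}

\begin{proof}
Choose a Heisenberg module of length $m$ with an irreducible submodule affording $\chi$, and let $e$ be the projection onto that submodule. By Lemma~\ref{blocks}(ii) and the minimality of $m$, we have $\Pi_Ie=0$ for all $I\ne0$. Hence $\Theta e=e$. Lemma~\ref{Theta} and \eqref{absorb} now give $\chi(1)\ge N^{1-\eta/2}$, which implies the first inequality.

Put $T=\Theta^s\omega(f)$ and $F(g)=\tr(T^*\omega(g))$. Since $s$ is even and $e\Theta=e$,
$$\frac{w_\chi(f)}{\chi(1)}=\|e\,\omega(f)\|_{\HS}^2\le\|\Theta^{s/2}\omega(f)\|_{\HS}^2=\E_gf(g)F(g).$$
Take $k=\lfloor\eta n/(10m)\rfloor$, so that $k\ge\eta n/(20m)$ and $km\le n/10$. By H\"older's inequality and Theorem~\ref{moment}, the last average is at most
$$\|f\|_1^{1-1/(2k)}\,\|f\|_\infty^{1/(2k)}\,\|F\|_{2k}\le q^{\delta n^2/(2k)}\,q^{4km^2}\,\|T\|_*.$$
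Here $q^{\delta n^2/(2k)}\le N^{20\delta/\eta}\le N^\eta$ and $q^{4km^2}\le N^\eta$. The second inequality follows from Proposition~\ref{starbound} and the fact that $\chi(1)\le N$.
\end{proof}

We shall use the theorem of Liebeck and Shalev \cite[Theorem~1.2]{LiSh} that, for fixed $t>0$,
\begin{equation}\label{zeta}
\sum_{\chi\in\Irr(G)}\chi(1)^{-t}\longrightarrow1\qquad\text{as }n\to\infty,\text{ uniformly in }q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Bound}]
Call $\theta>0$ \emph{good} if the theorem holds with $\epsilon=\theta$. Taking $K=G$ and $K=1$ in the definition, we see that a $\delta$-global function satisfies $\|f\|_1\le1$ and $\|f\|_\infty\le q^{\delta n^2}$. In particular $w_\chi(f)\le\chi(1)^2$, so $2$ is good. It is enough to show that if $\theta\le2$ is good, then $\theta/2+11\eta$ is good for every $0<\eta<1$.

Let $\delta_1$ and $n_1$ be the constants belonging to $\theta$. Put $c=c(\eta)$ and $\delta=\min(\delta_1,c\eta/12)$; then $\delta\le\eta^2/20$. Let $f$ be $\delta$-global, let $n\ge2n_1$ be large in terms of $\eta$, and put $m=m(\chi)$. If $m=0$, then $\chi$ is trivial and $w_\chi(f)\le1$. If $m>cn$, then Parseval's identity and Lemma~\ref{level} give
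$$w_\chi(f)\le\|f\|_1\|f\|_\infty\le q^{\delta n^2}\le\chi(1)^\eta.$$

Suppose that $1\le m\le cn$, and let $K$ be standard of corank at most $m$. By \eqref{index}, $[G:K]\le N^4$. For each $g$, the function $[G:K]^{-\delta}f_{g,K}$ is $\delta$-global on the classical group $K$, whose dimension is at least $n/2$. Since $\theta$ is good, \eqref{zeta} for $K$ gives
$$\cE_N(f_{g,K})\le N^{8\delta}\sum_{\substack{\sigma\in\Irr(K)\\ \sigma(1)\le N}}\sigma(1)^\theta\le N^{8\delta+\theta+\eta}\sum_{\sigma\in\Irr(K)}\sigma(1)^{-\eta}\le N^{\theta+2\eta}.$$
Thus $Y\le N^{\theta+2\eta}$, and by Proposition~\ref{step},
\[
w_\chi(f)\le N^{\theta/2+5\eta}\le\chi(1)^{(1+\eta)(\theta/2+5\eta)}\le\chi(1)^{\theta/2+11\eta}.\qedhere
\]
\end{proof}

\section{Counting factorizations}

Call a non-empty set $\delta$-global if its normalized indicator function is.

\begin{prop}\label{mixing}
There are absolute constants $\delta>0$ and $n_2$ such that, if $B_1,B_2,B_3$ are $\delta$-global subsets of a classical group $H$ of dimension at least $n_2$, then $|B_1B_2|\ge0.99\,|H|$ and $B_1B_2B_3=H$.
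\end{prop}

\begin{proof}
Apply Theorem~\ref{Bound} with $\epsilon=1/6$. Both sums in \eqref{Fourier} are then at most $\sum_{\chi\ne1}\chi(1)^{-1/4}$. By \eqref{zeta}, this is less than $0.01$ in large dimension.
\end{proof}

Given sets $A_1,A_2,A_3$ in a finite group $G$, a subgroup $H$, and elements $x_0,\ldots,x_3\in G$, put
\begin{equation}\label{Bi}
B_i:=H\cap x_{i-1}^{-1}A_ix_i.
\end{equation}
Then $A_1A_2\supseteq x_0B_1B_2x_2^{-1}$ and $A_1A_2A_3\supseteq x_0B_1B_2B_3x_3^{-1}$. If one of $x_{i-1},x_i$ is fixed and the other is averaged over $G$, the mean of $|B_i|/|H|$ is $|A_i|/|G|$. So if one $x_i$, or two consecutive ones, are prescribed, we can choose the rest one at a time, working outward, in such a way that none of the remaining densities decreases.

\begin{prop}\label{increment}
Let $G$ be a classical group of dimension $n\ge2n_2$, and let $A_1,A_2,A_3$ be subsets whose densities have product $\alpha>0$. Then \eqref{goal} holds for some $x,y,z$ and some standard subgroup $H$ with $[G:H]\le\alpha^{-12/\delta}$.
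\end{prop}

\begin{proof}
Choose a standard subgroup $H$ and elements $x_0,\ldots,x_3$ which maximize
$$[G:H]^{-\delta}\prod_{i=1}^3\frac{|B_i|}{|H|}.$$
The choice $H=G$ gives the value $\alpha$. Hence the $B_i$ are non-empty and $[G:H]\le\alpha^{-1/\delta}$.

If $H$ has corank greater than $n/2$, then $|H|\le q^{n^2/4}$, so $[G:H]\ge|G|^{1/12}$. In this case $|G|\le\alpha^{-12/\delta}$, and the trivial subgroup satisfies the conclusion.

Otherwise $H$ is a classical group of dimension at least $n_2$, and by Proposition~\ref{mixing} it suffices to show that each $B_i$ is $\delta$-global in $H$. Suppose instead that for some $i$, some standard $K\le H$, and some $g\in H$,
$$\frac{|B_i\cap gK|}{|K|}>[H:K]^\delta\,\frac{|B_i|}{|H|}.$$
Put $y_{i-1}=g$ and $y_i=1$. By the averaging argument above, applied in $H$, we can choose the other $y_j\in H$ so that
$$\frac{|K\cap y_{j-1}^{-1}B_jy_j|}{|K|}\ge\frac{|B_j|}{|H|}\qquad(j\ne i).$$
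Then $K$ and $x_0y_0,\ldots,x_3y_3$ give a value larger than the maximum, a contradiction.
\end{proof}

It remains to deduce Theorems~\ref{Three} and~\ref{Main}.

\begin{proof}[Proof of Theorem~\ref{Three}]
Suppose first that $G$ is the quotient by its center of a classical group, in our sense, of dimension at least $2n_2$. Apply Proposition~\ref{increment} to the inverse images of the $A_i$, which have the same densities. The conclusion \eqref{goal} passes to $G$, and the index does not increase.

This leaves the groups of bounded rank, and the groups $\Sp_n(q)$ with $q$ even and $n$ large. Let $D$ be the least degree of a non-trivial irreducible character of $G$. By \cite{LS}, $D\to\infty$ as $|G|\to\infty$; we have $|G|\le D^b$ in the bounded rank case, for an absolute constant $b$; and $D\ge q^{n/2}$ in the symplectic case.

Finitely many groups can be absorbed into the constant $C$: either $\alpha=1$ and we take $H=G$, or $\alpha\le1-1/|G|$ and we take $H=1$. So assume that $D\ge10^4$. By Parseval's identity and the Cauchy--Schwarz inequality, the two sums in \eqref{Fourier} are at most $(D\alpha)^{-1}$ and $(D\alpha)^{-1/2}$. If $\alpha\ge D^{-1/2}$, we may therefore take $H=G$.

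Now let $D\le\alpha^{-2}$. In bounded rank, $|G|\le\alpha^{-2b}$ and we take $H=1$. In the symplectic case, the subgroup $G_1=\Omega_n^+(q)$ has index
$$q^{n/2}(q^{n/2}+1)\le D^3\le\alpha^{-6}.$$
Form the sets \eqref{Bi} for $G_1$, choosing the $x_i$ so that no density decreases. Proposition~\ref{increment}, applied to these subsets of $G_1$, gives \eqref{goal} for a subgroup of index at most $\alpha^{-6-12/\delta}$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Apply Theorem~\ref{Three} to the sets $A$, $A^{-1}$, and $G$. We obtain a subgroup $H$ of index at most $\alpha^{-2C}$ and a set $Z\subseteq H$ with $|Z|>|H|/2$ and $xZy\subseteq AA^{-1}$. For every $h\in H$ the sets $hZ$ and $Z$ meet, so $ZZ^{-1}=H$. Since $AA^{-1}$ is closed under inversion,
\[
AA^{-1}AA^{-1}\supseteq(xZy)(xZy)^{-1}=xHx^{-1}.\qedhere
\]
\end{proof}

\end{document}
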